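# No measurement design beats the Gaussian: sharp constants for approximate sharpness and null space conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The accuracy of convex decoders, and of the restarted first-order methods that implement them, is governed by null space and approximate sharpness constants of the measurement matrix. We determine how small these constants can be over all matrices. For every separable norm, and for the nuclear norm, we compute the limit of the best null space constant at every undersampling ratio, when the sparsity or rank grows sublinearly. Gaussian matrices attain it. We also obtain the leading constant in the Kashin–Garnaev–Gluskin theorem: the Gelfand width of the $l^1$ ball is $(1+o(1))\sqrt{2\log(N/m)/m}$ when $m\ll N=m^{1+o(1)}$. For the nuclear norm ball it is $(2+o(1))\sqrt{n/m}$ when $n\ll m\ll n^2$. The same argument gives the order of the width for two-dimensional total variation. All the lower bounds follow from one converse to Gordon's escape theorem, valid for every deterministic matrix.

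## 1. Introduction

Suppose that $x\in\mathbb R^N$ is to be recovered from data $b=Ax+e\in\mathbb R^m$, where $m<N$. Writing $|\cdot|$ for the Euclidean norm, the usual decoder is
$$\min_{\hat x}\ \mathcal J(\hat x)\quad\text{s.t.}\quad |A\hat x-b|\le\varsigma, \tag{1.1}$$
where $\mathcal J$ is a seminorm. Colbrook [8] showed that many recovery guarantees for (1.1) take the form of an approximate sharpness condition,
$$|\hat x-x|\le C_1\big[\mathcal J(\hat x)-\mathcal J(x)+C_2(|A\hat x-b|-\varsigma)+c(x,b)\big]. \tag{1.2}$$
Under (1.2), his algorithm WARPd converges linearly down to an error of order $C_1c(x,b)$. The remaining freedom lies in the choice of $A$. How small can the constants be with $m$ measurements, and can a designed matrix do better than a random one?

We work mainly in two models.

- In the **block model**, $N=nd$ and $\mathcal J(z)=\sum_{j=1}^n\|z_j\|$, where $\|\cdot\|$ is any norm on $\mathbb R^d$. A *tail space of order $s$* consists of the vectors that vanish on a prescribed set of at most $s$ blocks.
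- In the **matrix model**, $N=n^2$ and $\mathcal J$ is the nuclear norm on $\mathbb R^{n\times n}$. A *tail space of order $s$* consists of the matrices whose columns lie in a prescribed subspace of codimension at most $s$.

Let $\rho_s(A)$ and $r(A)$ be the least constants, possibly infinite, such that
$$|z-P_Ez|\le\rho_s(A)\,\mathcal J(P_Ez),\qquad |z|\le r(A)\,\mathcal J(z) \tag{1.3}$$
for all $z\in\ker A$ and all tail spaces $E$ of order $s$. For the $l^1$ and nuclear norms, $\sqrt s\,\rho_s(A)$ is the best constant $\rho$ in the robust null space properties of [8, Definitions 3.2 and 4.1]. The number $r_m(\mathcal J)=\inf_A r(A)$ is the Gelfand width of the unit ball of $\mathcal J$. Infima over $A$ always run over all of $\mathbb R^{m\times N}$.

**Theorem 1.1 (Gaussian matrices are asymptotically optimal).** *Let $n\to\infty$ with $m/N\to\delta\in(0,1)$, $s\to\infty$ and $s/n\to0$.*

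*(a) Fix any norm on $\mathbb R^d$. Let $g_1$ be standard Gaussian in $\mathbb R^d$, put $h_\lambda=\operatorname{prox}_{\lambda\|\cdot\|}(g_1)$, and choose $\lambda>0$ with $\mathbb E\langle g_1,h_\lambda\rangle=\delta d$. In the block model,*
$$\sqrt m\,\inf_A\rho_s(A)\longrightarrow\Big(\frac{\delta d\lambda}{\mathbb E\|h_\lambda\|}\Big)^{1/2}.$$

*(b) Let $\xi$ have density $\pi^{-1}\sqrt{4-t^2}$ on $[0,2]$, and choose $\lambda\in(0,2)$ with $\mathbb E\,\xi(\xi-\lambda)_+=\delta$. In the matrix model,*
$$\sqrt{m/n}\,\inf_A\rho_s(A)\longrightarrow\Big(\frac{\delta\lambda}{\mathbb E(\xi-\lambda)_+}\Big)^{1/2}.$$

*In both cases, a matrix with independent standard Gaussian entries attains the limit in probability.*

For the $l^1$-norm, the equation for $\lambda$ reads $\mathbb P(|g_1|>\lambda)=\delta$. At $\delta=1/2$ the limit is $1.063\ldots$. Some condition on $s$ is needed, since an equiangular tight frame with $N=2m$ has $\sqrt m\,\rho_1(A)\le 2^{-1/2}+o(1)$. Theorem 1.1 says that every such advantage disappears as $s$ grows, however slowly. It plays the role that the Alon–Boppana bound plays for expander graphs.

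**Theorem 1.2 (Gelfand widths).**

*(a) If $N/m\to\infty$ and $\log N/\log m\to1$, then the $l^1$-norm on $\mathbb R^N$ satisfies*
$$r_m=(1+o(1))\sqrt{\frac{2\log(N/m)}{m}}.$$

*(b) If $m/n\to\infty$ and $m/n^2\to0$, then the nuclear norm on $\mathbb R^{n\times n}$ satisfies*
$$r_m=(2+o(1))\sqrt{n/m}.$$

*(c) Fix $\alpha\in(0,1)$. If $N^\alpha\le m\le N/2$, then the periodic anisotropic total variation (TV) of square images with $N$ pixels satisfies*
$$r_m\asymp_\alpha\frac{\log^{3/4}(eN/m)}{\sqrt m}.$$

We do not determine the exact Gelfand width at fixed $\delta$, or the constant in (a) when $N\ge m^{1+c}$. The theorems concern uniform stable recovery in the Euclidean norm. They do not assert that Gaussian matrices have the best threshold for exact recovery.

### 1.1. Sharpness constants and arbitrary decoders

Let $\mathcal J=\|B\cdot\|_1$. Take $c(x,b)=2\sigma_s(Bx)+C_2(|Ax-b|+\varsigma)$ as in [8], where $\sigma_s$ is the $l^1$ distance to the $s$-sparse vectors. Setting $x=0$, $b=0$ and $\hat x\in\ker A$ in (1.2) gives $C_1\ge r(A)$.

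Conversely, splitting $z$ along $\ker A$ gives $|z|\le r(A)\mathcal J(z)+C|Az|$ for some finite $C$. For $z=\hat x-x$, the triangle inequality gives
$$\mathcal J(z)\le\mathcal J(\hat x)-\mathcal J(x)+2\sigma_s(Bx)+2\sqrt s\,\|B\|\,|z|.$$
Hence (1.2) holds with $C_1=r(A)/(1-2\sqrt s\|B\|r(A))$ and a finite $C_2$, provided the denominator is positive. When $\sqrt s\|B\|r_m\to0$, the best possible sharpness constant is therefore $(1+o(1))r_m$.

The lower bounds also apply to every other decoder, including neural networks. Two kernel vectors $\pm z$ produce the same data, so any decoder has worst-case error at least $r_m$ on the unit ball of $\mathcal J$.

### 1.2. Connections with previous work

**Sharpness and restarts:** Recovery conditions were linked to convergence rates in [8, 22]. Adcock, Colbrook and Neyra-Nesterenko [1] removed the need to know the constants. These works take the measurement matrix as given.

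**Gaussian matrices:** Our upper bounds use Gordon's theorem [15] in the manner of [2, 6]. Exact constants for Gaussian matrices and $l^p$ balls, in a non-uniform setting, appear in [11]. Universality theorems [21] extend Gaussian predictions to other random ensembles. They give no lower bound for an arbitrary matrix.

**Widths:** The order in Theorem 1.2(a) is due to Kashin [17] and Garnaev and Gluskin [14]; see also [13]. For the order in (b), see [5, 7], and for mixed norms, see [10]. To our knowledge, neither leading constant was known.

**Total variation:** Needell and Ward [20] proved stable recovery with a logarithmic loss, which they conjectured to be an artifact of their proof. Cai and Xu [4] showed that $O(s\log^3N)$ Gaussian measurements give exact recovery. By (c), an error bound of order $\sigma_s(\nabla x)/\sqrt s$ requires $m\gtrsim_\alpha s\log^{3/2}(eN/m)$ in the stated range, whatever the matrix and decoder. The exponent $3/4$ goes back to Leighton and Shor [18]. We use the form given by Ding and Wirth [9], which Zhang [23] has applied to TV denoising.

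**Ingredients of the proof:** Selecting a direction by averaging leverage scores is familiar from spectral sparsification [3], and moving inside a kernel is familiar from discrepancy theory [19]. The matrix case uses a theorem of Heinävaara [16].

### 1.3. Notation

All spaces are real. We write $g$ for a standard Gaussian vector in $\mathbb R^N$, $P_E$ for the orthogonal projection onto $E$, and $\|\cdot\|_*$ for the dual of the block norm. We put $p'=p/(p-1)$ and $\operatorname{Var}(h)=\mathbb E|h-\mathbb Eh|^2$. The proximal map is $\operatorname{prox}_F(x)=\operatorname{argmin}_z\{F(z)+\frac12|z-x|^2\}$. The pseudoinverse of $\Gamma$ is $\Gamma^+$.

### 1.4. Outline of paper

Section 2 proves the comparison theorem. Section 3 applies it to separable norms, section 4 to the nuclear norm, and section 5 to total variation.

## 2. The comparison theorem

### 2.1. Lifts and statement

A *lift of size $q$* of the block norm consists of a subspace $L\subset\mathbb R^q$ and a linear surjection $T_0:L\to\mathbb R^d$ with $\|T_0v\|\le\|v\|_1$. It is *exact* if every $z$ has a preimage with $\|v\|_1=\|z\|$. For example, if $B$ is injective with $q$ rows, then the range of $B$ gives an exact lift of $\|B\cdot\|_1$.

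The following notation lets us treat both models together.

| | $\mathcal L$ | $T:\mathcal L\to\mathbb R^N$ | $\lVert\cdot\rVert_p$ | $M$ | $D$ | $w$ |
|---|---|---|---|---|---|---|
| Block | $L^n$ | $T_0$ in each block | $l^p$-norm | $nq$ | $d$ | $\mathbb E\lVert g_1\rVert_*$ |
| Matrix | $\mathbb R^{n\times n}$ | identity | Schatten norm | $n$ | $2n$ | $\mathbb E\lVert g\rVert_{\rm op}\le2\sqrt n$ |

A tail space $E$ has a counterpart $\hat E\subset\mathcal L$, defined by the same blocks or the same column subspace. The projection $P_{\hat E}$ is a contraction for $\|\cdot\|_p$, and $TP_{\hat E}=P_ET$.

A *field* is an $\mathcal L$-valued measurable function $v$ of $g$ with
$$[v]:=(\mathbb E\|v\|_p^p)^{1/p}<\infty.$$
Put $G(v)=\mathbb E\langle g,Tv\rangle$ and $Z=M^{1/p'}$. Let $\omega$ be the $L^{p'}$-norm of the random variable whose mean is $w$. Kahane's inequality gives $\omega\lesssim\sqrt{p'}\,w$. Jensen's and Hölder's inequalities give
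$$\mathcal J(\mathbb ETv)\le Z[v],\qquad |G(v)|\le\omega Z[v]. \tag{2.1}$$

**Theorem 2.1 (Comparison).** *Let $1<p\le3/2$ and $0<\epsilon<1/4$. Put $K=1/(\epsilon(p-1))$, let $s\ge e^{150K}$ be an integer, and set*
$$m'=\frac{m+1}{1-4\epsilon}+2sD.$$
*For every $A\in\mathbb R^{m\times N}$ with $\rho_{2s}(A)<\infty$, and every field $v$ with $\mathbb ETv=0$,*
$$\frac{G(v)^2}{m'}-\mathbb E|Tv|^2\le Z^2[v]^2\max\Big\{\rho_{2s}(A)^2,\ \frac{\omega^2}{m'\sqrt s}\Big\}. \tag{2.2}$$

The left side does not involve $A$. To prove (2.2), we allow the tail of a kernel vector to be random and reward its correlation with $g$. If the optimal tail is correlated with $g$, integration by parts shows that it has $m'>m$ degrees of freedom. The surplus allows a definite improvement, at the price of removing one more block or two more rows from the tail. Such improvements cannot continue for long.

### 2.2. Three lemmas

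**Lemma 2.2 (A cheap linear relation).** *Let $x_1,\dots,x_J\in\mathbb R^k$ and $\gamma_j\in(0,1]$, with $\theta:=k/\sum_j\gamma_j<1$. There are an index $i$ and coefficients $\zeta_j$ such that*
$$\zeta_i=1,\qquad\sum_j\zeta_jx_j=0,\qquad\sum_{j\ne i}(\gamma_j^{-1}-1)\zeta_j^2\le\theta.$$

*Proof.* Put $\pi_j=\theta\gamma_j$ and $a_j=\pi_j/(1-\pi_j)$. Let $P$ be the orthogonal projection onto $\{y:\sum_j\sqrt{a_j}\,y_jx_j=0\}$. Since $\operatorname{tr}P\ge J-k=\sum_j(1-\pi_j)$, some $i$ has $P_{ii}\ge1-\pi_i$.

Let $y$ be the $i$th column of $P$ divided by $P_{ii}$. Then $y_i=1$ and $\sum_{j\ne i}y_j^2=P_{ii}^{-1}-1\le a_i$. The coefficients $\zeta_j=\sqrt{a_j/a_i}\,y_j$ give a linear relation with $\sum_{j\ne i}\zeta_j^2/a_j\le1$. Finally, $\theta/a_j=\gamma_j^{-1}-\theta\ge\gamma_j^{-1}-1$. ∎

For any $v,y\in\mathcal L$, there are functions $\tilde v,\tilde y$ in some $L^p$ space such that $\|av+by\|_p=\|a\tilde v+b\tilde y\|_{L^p}$ for all real $a,b$. This is trivial in the block model. In the matrix model it is Heinävaara's theorem [16] that every real two-dimensional subspace of the Schatten $p$-class is isometric to a subspace of $L^p$.

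Let $\phi(v)$ be the gradient of $\frac1p\|v\|_p^p$, and define
$$H(v,y)=\lim_{t\to0}\frac{\|v+ty\|_p^p+\|v-ty\|_p^p-2\|v\|_p^p}{pt^2}=(p-1)\int|\tilde v|^{p-2}\tilde y^2.$$
The integrand is $0$ where $\tilde y=0$, and $+\infty$ where $\tilde v=0\ne\tilde y$. The equality follows from dominated convergence when the integral is finite, and from Fatou's lemma otherwise. When $H(v,y)<\infty$, Cauchy–Schwarz and the inequality $|t|^p\le1+t^2$ give
$$\langle\phi(v),y\rangle^2\le\frac{\|v\|_p^p\,H(v,y)}{p-1},\qquad\|y\|_p^p\le\|v\|_p^p+\frac{H(v,y)}{p-1}. \tag{2.3}$$

The next lemma shows that a second-order upper bound can fail significantly only on a limited set of scales.

**Lemma 2.3 (Step sizes).** *Suppose that $H(v,y)<\infty$. Let $R(\eta)$ be the positive part of*
$$\|v+\eta y\|_p^p-\|v\|_p^p-p\eta\langle\phi(v),y\rangle-\tfrac p2\eta^2H(v,y).$$
*Then $\int_{\mathbb R}R(\eta)|\eta|^{-3}\,d\eta\le18H(v,y)/(p-1)$.*

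*Proof.* Put $\psi(t)=\min\{|t|^3,|t|^{3/2}\}$. We have
$$|1+t|^p\le1+pt+\tfrac12p(p-1)t^2+3\psi(t).$$
For $|t|\le1$, this follows from the binomial series, since $\sum_{k\ge2}|\binom pk|=p-1$. For $|t|\ge1$, it follows from $|1+t|^p-1-pt\le3|t|^{3/2}$.

Substitute $t=\eta\tilde y/\tilde v$ on $\{\tilde v\ne0\}$, multiply by $|\tilde v|^p$ and integrate. The claim follows from $\int_{\mathbb R}\psi(a\eta)|\eta|^{-3}d\eta=6a^2$. ∎

Given a tail space $E$ of order $k$, call a vector *removable* if it is orthogonal to a tail space $E'\subset E$ of order $k+2$ with $\dim E-\dim E'\le D$.

**Lemma 2.4 (Smoothed proximal maps).** *Let $E$ be a tail space, $\Lambda,\tau>0$ and $f\in\mathbb R^N$. Define*
$$V(x)=\operatorname*{argmin}_{y\in\hat E}\Big\{\tfrac12|Ty-x|^2+\tfrac\Lambda p\|y\|_p^p\Big\},\qquad v=V(f+\tau g).$$
*There is a symmetric matrix $0\preceq\Gamma\preceq I$, with range in $E$, that has the following properties.*

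*(i) $\mathbb E[(Tv)g^\top]=\tau\Gamma$.*

*(ii) There is a linear map $W$ from the range of $\Gamma$ to $\hat E$-valued fields such that $\mathbb E\,TWz=z$ and*
$$\operatorname{Var}(TWz)+\Lambda\,\mathbb EH(v,Wz)\le\langle z,\Gamma^+z\rangle-|z|^2. \tag{2.4}$$

*(iii) The range of $\Gamma$ has an orthonormal eigenbasis in which all but at most $D$ vectors are removable.*

*Proof.* The map $X=TV$ is the proximal map of a convex function with domain $E$. It is therefore $1$-Lipschitz and is the gradient of a convex function. Put $\Gamma=\mathbb EX'(f+\tau g)$. Gaussian integration by parts gives (i).

Subtracting the optimality conditions at two points $x_1,x_2$ gives
$$\langle x_1-x_2,X_1-X_2\rangle=|X_1-X_2|^2+\Lambda\langle\phi(V_1)-\phi(V_2),V_1-V_2\rangle, \tag{2.5}$$
where $X_j=X(x_j)$ and $V_j=V(x_j)$. In the block model, $V$ is locally bounded and $\phi$ is strongly monotone on bounded sets, so (2.5) makes $V$ locally Lipschitz. In the matrix model $V=X$. In both cases $V$ is differentiable almost everywhere.

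Take $x_1=x+ta$ and $x_2=x$ in (2.5), divide by $t^2$, and let $t\to0$. For almost every $x$ and all $a$, we obtain
$$|X'(x)a|^2+\Lambda H\big(V(x),V'(x)a\big)\le\langle a,X'(x)a\rangle. \tag{2.6}$$
In the block model, the limit is taken coordinatewise. A coordinate with $V(x)_j=0$ contributes $|V(x+ta)_j|^p/t^2\ge0$, and boundedness of this term forces $(V'(x)a)_j=0$. In the matrix model, identify $E$ with $\mathbb R^{n_0\times n}$. Since $p>1$, the proximal map sends nonzero singular values to nonzero singular values. Thus $V(x)$ has full rank for almost every $x$, and $\|\cdot\|_p^p$ is smooth on $E$ near $V(x)$.

Now set $Wz=V'(f+\tau g)\Gamma^+z$. Taking expectations in (2.6) proves (2.4), and (2.3) shows that $Wz$ is a field.

In the block model, $\Gamma$ is block diagonal, which proves (iii). In the matrix model, choose orthonormal bases in which $P_Ef$ is diagonal. For any signs $\varepsilon_1,\dots,\varepsilon_n$, the map $(z_{ij})\mapsto(\varepsilon_i\varepsilon_jz_{ij})$ fixes $P_Ef$, preserves the Gaussian law and commutes with $X$. Hence it commutes with $\Gamma$.

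It follows that $\Gamma$ preserves the diagonal matrices, a space of dimension at most $n$. For each $i<j$, it also preserves the matrices supported on the positions $(i,j)$ and $(j,i)$. These matrices occupy at most two rows, so they are removable. ∎

### 2.3. Proof of Theorem 2.1

**Step 1: An extremal problem.** Call a pair $(u,v)$ *$k$-admissible* if, for some tail space $E$ of order $2k$, the vector $u$ lies in $E^\perp$, the field $v$ takes values in $\hat E$, and
$$A(u+\mathbb ETv)=0.$$
Define
$$Q(u,v)=|u|^2+\frac{G(v)^2}{m'}-\operatorname{Var}(Tv).$$
For $0\le k\le s$, let $\Lambda_k$ be the supremum of $Q$ over $k$-admissible pairs with $[v]\le1$.

Write $\rho=\rho_{2s}(A)$ and $\Omega=Z^2\omega^2/m'$. By (1.3) and (2.1), admissible pairs satisfy $|u|\le\rho Z[v]$ and $G(v)^2/m'\le\Omega[v]^2$. Thus
$$0\le\Lambda_0\le\dots\le\Lambda_s\le Z^2\rho^2+\Omega.$$
By homogeneity, $Q(u,v)\le\Lambda_k[v]^2$ for every $k$-admissible pair. If $\mathbb ETv=0$, then $(0,v)$ is $0$-admissible. It therefore suffices to assume that $\Lambda_0>Z^2\rho^2$ and to prove that $\Lambda_0\le\Omega/\sqrt s$.

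Under this assumption, some $k<s$ satisfies
$$\Lambda_{k+1}\le\Lambda_k+\Omega/s. \tag{2.7}$$
Put $\Lambda=\Lambda_k$. This supremum is attained. Indeed, $u$ and $P_E$ range over compact sets, and the unit ball of $L^p$ is weakly compact. The maps $G$ and $v\mapsto\mathbb ETv$ are weakly continuous, and the variance is weakly lower semicontinuous.

Let $(u,v)$ be a maximizer, with tail space $E$. Since $\Lambda>Z^2\rho^2$, we have $[v]=1$ and $G(v)\ne0$. After changing the sign of the pair if necessary, $\tau:=G(v)/m'>0$.

**Step 2: The maximizer has $m'$ degrees of freedom.** Perturb $v$ by a bounded $\hat E$-valued field $y$ with $\mathbb ETy=0$. Admissibility is preserved, so the derivative of $Q-\Lambda[v]^2$ vanishes. That is, the linear functional
$$y\mapsto\mathbb E\big[\langle Tv-\tau g,Ty\rangle+\Lambda\langle\phi(v),y\rangle\big]$$
is zero whenever $\mathbb ETy=0$. It therefore equals $\langle f,\mathbb ETy\rangle$ for some $f\in\mathbb R^N$.

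This is the optimality condition defining $V$ in Lemma 2.4, so $v=V(f+\tau g)$ almost surely. Part (i) of that lemma gives $m'\tau=G(v)=\tau\operatorname{tr}\Gamma$. Hence
$$\operatorname{tr}\Gamma=m'. \tag{2.8}$$

**Step 3: An improving direction.** Let $e_j$ be the eigenbasis in Lemma 2.4(iii), with eigenvalues $\gamma_j\in(0,1]$. Define $\chi(z)=\mathbb E\langle\phi(v),Wz\rangle$. By (2.3), (2.4) and $[v]=1$,
$$\Lambda(p-1)\chi(z)^2\le\langle z,\Gamma^+z\rangle.$$
Taking $z=\sum_j\gamma_j\chi(e_j)e_j$ gives $\Lambda(p-1)\sum_j\gamma_j\chi(e_j)^2\le1$.

Discard the indices with $\Lambda(p-1)\chi(e_j)^2>1/s$. Their eigenvalues sum to at most $s$. Discard also the indices for which $e_j$ is not removable. By (2.8), the remaining eigenvalues sum to at least
$$m'-s-D\ge\frac{m+1}{1-4\epsilon}.$$

Apply Lemma 2.2 to the remaining vectors $x_j=(Ae_j,\chi(e_j))\in\mathbb R^{m+1}$, and put $z=\sum_j\zeta_je_j$. Then $Az=0$, $\chi(z)=0$ and $\langle z,e_i\rangle=1$. Set
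$$y=W(z-e_i),\qquad \nu=\Lambda\,\mathbb EH(v,y).$$
By (2.4) and the choice of indices,
$$\operatorname{Var}(Ty)+\nu\le1-4\epsilon,\qquad\big(\mathbb E\langle\phi(v),y\rangle\big)^2=\chi(e_i)^2\le\frac1{s\Lambda(p-1)}. \tag{2.9}$$

Let $E'\subset E$ be a tail space witnessing that $e_i$ is removable. For $\eta>0$, define
$$v^\pm=P_{\hat E'}(v\pm\eta y),\qquad u^\pm=(I-P_{E'})(u+\mathbb ETv\pm\eta z).$$
Both $u$ and $e_i$ are orthogonal to $E'$, so $u^\pm+\mathbb ETv^\pm=u+\mathbb ETv\pm\eta z\in\ker A$. Thus both pairs are $(k+1)$-admissible.

Write $\operatorname{av}$ for the average over the two signs. We have
$$\operatorname{av}|u^\pm|^2\ge|u|^2+\eta^2,\qquad\operatorname{av}\operatorname{Var}(Tv^\pm)\le\operatorname{Var}(Tv)+\eta^2\operatorname{Var}(Ty).$$
Moreover, $\operatorname{av}G(v^\pm)=\tau\operatorname{tr}(P_{E'}\Gamma)\ge\tau(m'-D)$. Consequently
$$\operatorname{av}\frac{G(v^\pm)^2}{m'}\ge\frac{G(v)^2}{m'}-2D\tau^2,\qquad 2D\tau^2\le\frac{m'\tau^2}{s}\le\frac\Omega s.$$
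With $t=\eta^2/\Lambda$, these bounds and (2.9) give
$$\operatorname{av}Q(u^\pm,v^\pm)\ge\Lambda+\Lambda(\nu+4\epsilon)t-\Omega/s. \tag{2.10}$$

**Step 4: Choosing the step.** Apply Lemma 2.3 for each value of $g$ and take expectations. Since $\nu\le1$,
$$\int_0^\infty\frac{\mathbb E[R(\eta)+R(-\eta)]}{t}\,\frac{d\eta}\eta\le\frac{18}{p-1}.$$
The range $\epsilon e^{-72K}\le t\le\epsilon$ has measure $36K$ under $d\eta/\eta$. It therefore contains a step with $\mathbb E[R(\eta)+R(-\eta)]\le\epsilon t/2$. For this step,
$$[v^\pm]^p\le[v\pm\eta y]^p\le1\pm\beta+\tfrac p2(\nu+\epsilon)t,$$
where $\beta=p\eta\,\mathbb E\langle\phi(v),y\rangle$. By (2.9), $\beta^2\le p^2t/(s(p-1))\le\epsilon t$.

For $x\ge-1$ we have $(1+x)^{2/p}\le1+2x/p+x^2$. Hence
$$\operatorname{av}[v^\pm]^2\le1+(\nu+\epsilon)t+\beta^2+t^2\le1+(\nu+3\epsilon)t\le2.$$
Together with (2.7), this yields
$$\operatorname{av}Q(u^\pm,v^\pm)\le\Lambda+\Lambda(\nu+3\epsilon)t+2\Omega/s.$$
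Comparison with (2.10) gives $\epsilon t\Lambda\le3\Omega/s$. Since $K\ge2/\epsilon$,
$$\Lambda_0\le\Lambda\le3\epsilon^{-2}e^{72K}\,\Omega/s\le e^{75K}\,\Omega/s\le\Omega/\sqrt s.\qquad∎$$

### 2.4. The matching bound for Gaussian matrices

We use Gordon's theorem in the following form [15]; see also [12, Theorem 9.21]. Let $\mathcal S$ be a closed subset of the unit sphere whose Gaussian width $w(\mathcal S)=\mathbb E\sup_{z\in\mathcal S}\langle g,z\rangle$ is less than $\sqrt{m-1}$. For Gaussian $A$,
$$\mathbb P(\ker A\cap\mathcal S\ne\emptyset)\le\exp\Big(-\tfrac12\big(\sqrt{m-1}-w(\mathcal S)\big)^2\Big). \tag{2.11}$$

**Proposition 2.5.** *Work in the regime of Theorem 1.1. For $\mu=\mu(n)>0$, put $h=\operatorname{prox}_{\mu\mathcal J}(g)$ and $a=\mathbb E\mathcal J(h)$. Suppose that:*

*(i) $\mathbb E\langle g,h\rangle=(1+o(1))m$, $\mu a\asymp m$ and $w=O(\mu)$;*

*(ii) for each $\epsilon>0$, there are a lift, a fixed $p\in(1,3/2]$, and fields $v$ with $Tv=h$ and $Z[v]\le(1+\epsilon)a$ for large $n$.*

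*Then $\inf_A\rho_s(A)=(1+o(1))\sqrt{\mu/a}$, and Gaussian matrices attain this value in probability.*

*Proof.* The vector $g-h$ is a subgradient of $\mu\mathcal J$ at $h$. Therefore
$$\langle g,h\rangle=|h|^2+\mu\mathcal J(h),\qquad\langle g-h,z\rangle\le\mu\mathcal J(z)\quad\text{for all }z. \tag{2.12}$$
Also $\mathbb Eh=0$, because $h$ is odd in $g$.

Apply Theorem 2.1 with $\lfloor s/2\rfloor$ in place of $s$. Since $sD=o(m)$, the left side of (2.2) is $\mu a-(4\epsilon+o(1))m$. The term containing $\omega$ contributes $O(\mu^2a^2/(m\sqrt s))=o(m)$. For small $\epsilon$ and large $n$, it follows that $\rho_s(A)^2\ge(1-O(\epsilon))\mu/a$ for every $A$.

For the upper bound, put $\rho=(1+\epsilon)\sqrt{\mu/a}$. Let $\mathcal S$ consist of the unit vectors with $|z-P_Ez|\ge\rho\mathcal J(P_Ez)$ for some tail space $E$ of order $s$. By (2.12), such a vector satisfies
$$\langle g,z\rangle\le|g-P_Eg|+\frac\mu\rho|z-P_Ez|+|h|\,|P_Ez|\le|g-P_Eg|+\sqrt{\mu^2/\rho^2+|h|^2}.$$
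In the block model, $\mathbb E\max_E|g-P_Eg|\le\sqrt{sd}+\sqrt{2s\log(en/s)}$. In the matrix model this expectation is at most $2\sqrt{sn}$. Both bounds are $o(\sqrt m)$. Furthermore,
$$\mu^2/\rho^2+\mathbb E|h|^2=(1+o(1))m-\big(1-(1+\epsilon)^{-2}\big)\mu a.$$
Thus $w(\mathcal S)\le(1-c)\sqrt m$ for some $c>0$ and all large $n$. By (2.11), $\rho_s(A)\le\rho$ with probability tending to one. ∎

To pass to widths, suppose that $\mathcal J(u)\le\kappa|u|$ whenever $u$ is orthogonal to a tail space of order $s$. For $z\in\ker A$,
$$|z-P_Ez|\le r(A)\big(\kappa|z-P_Ez|+\mathcal J(P_Ez)\big).$$
Rearranging gives
$$\frac1{r(A)}\le\frac1{\rho_s(A)}+\kappa. \tag{2.13}$$

## 3. Sparse recovery

### 3.1. A general result

*Proof of Theorem 1.1(a).* The function $\lambda\mapsto\mathbb E\langle g_1,h_\lambda\rangle$ is continuous, equals $d$ at zero, and tends to zero at infinity. Hence the required $\lambda$ exists. Take $\mu=\lambda$ in Proposition 2.5. Then $a=n\,\mathbb E\|h_\lambda\|$, and condition (i) holds.

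For (ii), let the columns of $T_0$ be a fine finite net of the unit sphere of $\|\cdot\|$, and take $L=\mathbb R^q$. The net can be chosen so that each $z$ has a preimage of $l^1$-norm at most $(1+\epsilon/2)\|z\|$. In each block, lift $h$ to its preimage of least $l^p$-norm, which depends continuously on $h$. Then
$$Z[v]\le(1+\epsilon/2)\,n\,q^{1/p'}\big(\mathbb E\|h_\lambda\|^p\big)^{1/p}.$$
This is at most $(1+\epsilon)a$ when $p$ is close enough to one. Finally, $m\mu/a\to\delta d\lambda/\mathbb E\|h_\lambda\|$. ∎

Theorem 2.1 also allows the blocks to grow like a power of $m$.

**Theorem 3.1 (Growing blocks).** *For every $\epsilon\in(0,1)$ there is a constant $C_\epsilon$ with the following property. Suppose that the block norm has an exact lift of size $q$ and satisfies $|z|\le\|z\|\le q|z|$. If $w\ge C_\epsilon$ and $n\ge m\ge q^{C_\epsilon}$, then*
$$r_m(\mathcal J)\ge(1-\epsilon)\frac{w}{\sqrt m}.$$

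*Proof.* It suffices to obtain the factor $1-O(\epsilon)$ for small $\epsilon$. By restricting $A$ to $m$ blocks, we may assume that $n=m$. Note that $C_\epsilon\le w\le\sqrt d\le\sqrt q$. Put
$$p=1+\epsilon/\log q,\qquad s=\lceil q^{150/\epsilon^2}\rceil.$$
For large $C_\epsilon$, Theorem 2.1 applies, $m'=(1+O(\epsilon))m$, and $q\sqrt{2s}\le\epsilon\sqrt m/w$.

In block $j$, let $h_j$ be the almost surely unique maximizer of $\langle g_j,\cdot\rangle$ on the unit ball. Lift it to $v_j$ with $\|v_j\|_p\le1$. Then
$$\mathbb ETv=0,\qquad G(v)=mw,\qquad\mathbb E|Tv|^2\le m,\qquad Z[v]\le mq^{1/p'}\le me^\epsilon.$$
Thus (2.2) becomes
$$\frac{w^2}{m'}-\frac1m\le e^{2\epsilon}\max\Big\{\rho_{2s}(A)^2,\frac{\omega^2}{m'\sqrt s}\Big\}.$$
Since $\omega^2\lesssim p'w^2\le w^2\log s$, the second entry of the maximum is too small to account for the left side once $C_\epsilon$ is large. Hence $\rho_{2s}(A)\ge(1-O(\epsilon))w/\sqrt m$. Apply (2.13) at order $2s$, with $\kappa=q\sqrt{2s}$. ∎

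### 3.2. Example: the width of the $l^1$ ball

*Proof of Theorem 1.2(a).* Restrict to $m$ blocks of $d=\lfloor N/m\rfloor$ coordinates, each with the $l^1$-norm. Here $q=d\to\infty$, $\log q=o(\log m)$ and $w=(1+o(1))\sqrt{2\log d}$. Theorem 3.1 gives the lower bound.

For the upper bound, let $h$ be the soft thresholding of $g$ at $\lambda=\sqrt{2\log(N/m)}$. Then
$$\mathbb E|h|^2\lesssim N\lambda^{-3}e^{-\lambda^2/2}=o(m).$$
By (2.12), the unit vectors with $\|z\|_1\le1/r$ form a set of Gaussian width at most $\lambda/r+o(\sqrt m)$. Apply (2.11) with $r=(1+\epsilon)\lambda/\sqrt m$. ∎

## 4. Low-rank matrix recovery

Fix $\lambda\in(0,2)$ and put $\mu=\lambda\sqrt n$. The matrix $h=\operatorname{prox}_{\mu\mathcal J}(g)$ is obtained by soft thresholding the singular values of $g$. By the Marchenko–Pastur theorem, the mean empirical law of the singular values of $g/\sqrt n$ converges, with all moments, to the law of $\xi$. For fixed $p$, this gives
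$$\begin{aligned}
\mathbb E\langle g,h\rangle&\sim n^2\,\mathbb E\,\xi(\xi-\lambda)_+,\\
a:=\mathbb E\mathcal J(h)&\sim n^{3/2}\,\mathbb E(\xi-\lambda)_+,\\
Z[h]&\sim n^{3/2}\big(\mathbb E(\xi-\lambda)_+^p\big)^{1/p}.
\end{aligned}\tag{4.1}$$
In particular, if $p$ is close enough to one, then $Z[h]\le(1+\epsilon)a$ for large $n$.

*Proof of Theorem 1.1(b).* The required $\lambda$ exists by continuity, since $\mathbb E\xi^2=1$. By (4.1) and $w\le2\sqrt n$, both conditions of Proposition 2.5 hold. Moreover, $(m/n)\mu/a\to\delta\lambda/\mathbb E(\xi-\lambda)_+$. ∎

*Proof of Theorem 1.2(b).* Fix $\lambda\in(0,2)$ and a small $\epsilon$, and choose $p$ as above. Take $s=\lfloor\sqrt{m/n}\rfloor$, so that $s\to\infty$ and $sD=o(m)$. We have $G(h)\ge\mu a$ by (2.12), and $\mathbb E|h|^2\le n^2$. Dividing (2.2) by $a^2$ gives
$$\frac{\lambda^2n}{m'}-O(1/n)\le(1+\epsilon)^2\max\Big\{\rho_{2s}(A)^2,\ O\Big(\frac n{m\sqrt s}\Big)\Big\}.$$
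Both error terms are $o(n/m)$. Letting $n\to\infty$, and then $\epsilon\to0$ and $\lambda\to2$, gives
$$\inf_A\rho_{2s}(A)\ge(2-o(1))\sqrt{n/m}.$$
The lower bound follows from (2.13), with $\kappa=\sqrt{2s}=o(\sqrt{m/n})$.

The unit matrices of nuclear norm at most $1/r$ form a set of Gaussian width at most $2\sqrt n/r$. Taking $r=(2+\epsilon)\sqrt{n/m}$ in (2.11) gives the upper bound. ∎

## 5. An example with non-trivial matrix $B$

An analysis seminorm $\|B\cdot\|_1$ need not be separable. Theorem 3.1 still applies if it restricts to a block norm on $m$ identical windows that do not interact. We carry this out for total variation on the $\sqrt N\times\sqrt N$ torus, where $\|\nabla z\|_1$ sums the absolute differences across horizontal and vertical edges.

### 5.1. A single window

For $z$ supported in a rectangle $F\subset\mathbb Z^2$, let $\|z\|_F$ be its total variation on $\mathbb Z^2$. This norm has an exact lift whose size is the number of edges meeting $F$.

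Each $|z_{ij}|$ is at most half the variation along its row, and at most half the variation along its column. Multiplying these bounds and summing gives $|z|\le\|z\|_F/4$. For a square of side $\ell$, we have $q=2\ell(\ell+1)$ and $\|z\|_F\le4\ell|z|\le q|z|$.

By the coarea formula, the dual norm of $g$ is
$$\max_{\emptyset\ne U\subset F}\frac{|\sum_{j\in U}g_j|}{\#\partial U},$$
where $\partial U$ is the edge boundary. The maximum is attained on a connected set. Ding and Wirth [9, Theorem 1.6, Proposition 2.2 and the argument following it] show that its expectation for a square of side $\ell$ satisfies
$$w_\ell\asymp\log^{3/4}(2\ell). \tag{5.1}$$

### 5.2. Proof of Theorem 1.2(c)

**Lower bound.** Put $\ell=\lfloor\min\{m^c,\frac14\sqrt{N/m}\}\rfloor$, where $c>0$ is a small absolute constant.

Suppose first that $\ell$ exceeds a sufficiently large absolute constant. The torus contains $m$ pairwise non-adjacent squares of side $\ell$. On images supported in their union, total variation is the sum of the window norms. Theorem 3.1 with $\epsilon=1/2$ gives $r_m\ge w_\ell/(2\sqrt m)$. Since $m\ge N^\alpha$, we have $\log\ell\gtrsim_\alpha\log(eN/m)$, and (5.1) gives the claim.

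Otherwise $N/m$ is bounded in terms of $\alpha$. Every $A$ has a nonzero kernel vector supported on $m+1$ pixels. Hence $r_m\ge1/(4\sqrt{m+1})$, which suffices.

**Upper bound.** If $m<100$, then $N$ is bounded in terms of $\alpha$, and it is enough to measure the mean of the image. Otherwise put $k=\lfloor\sqrt m/10\rfloor$ and $\ell=\lfloor\sqrt N/k\rfloor$. Partition the torus into $k^2$ rectangles with sides $\ell$ or $\ell+1$.

Let $\Pi$ be the projection onto images that are constant on each rectangle. Let $z_F$ be the restriction of $z-\Pi z$ to $F$, and let $\mathrm{TV}_F(z)$ be the variation across the interior edges of $F$.

Joining pairs of pixels along a row and a column gives $\|z_F\|_1\le2\ell\,\mathrm{TV}_F(z)$. The absolute value of $z_F$ at either end of a row or column is at most its mean absolute value on that line plus its variation there. Summing over the four sides gives
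$$\|z_F\|_F\le3\,\mathrm{TV}_F(z)+\frac4\ell\|z_F\|_1\le11\,\mathrm{TV}_F(z).$$

Put $\lambda=2w_{\ell+1}$. Let $Y_F$ be the Euclidean distance from $g|_F$ to the dual ball of $\|\cdot\|_F$ of radius $\lambda$. Markov's inequality gives $\mathbb P(Y_F>0)\le1/2$, so $(\mathbb EY_F)^2\le\frac12\mathbb EY_F^2$. The Gaussian Poincaré inequality gives $\operatorname{Var}(Y_F)\le1$. Hence $\mathbb EY_F^2\le2$.

For $|z|=1$ we now have
$$\langle g,z\rangle\le|\Pi g|+11\lambda\|\nabla z\|_1+\Big(\sum_FY_F^2\Big)^{1/2}.$$
Take $r=44\lambda/\sqrt m$. The unit images with $\|\nabla z\|_1\le1/r$ form a set of Gaussian width at most
$$(1+\sqrt2)k+\sqrt m/4\le\sqrt m/2.$$
By (2.11), some matrix has $r(A)\le r$. Since $\ell\le20\sqrt{N/m}$, (5.1) completes the proof. ∎
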